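\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bs}{\mathrm{Bs}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Graded rings of paramodular forms of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest weight of a generator of the graded ring of paramodular forms of degree two, for every sufficiently large level not divisible by $4$ or $9$. It is $16$, $17$ or $18$, depending on which Humbert surfaces of discriminants $4$, $5$ and $9$ occur. Weight $18$ suffices at every large level, and weight $35$ suffices at every level.
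\end{abstract}

\maketitle

\section{Introduction}

The paramodular forms of degree two and level $N$ are the Siegel modular forms for the stabilizer $K(N)\subset \mathrm{Sp}_4(\mathbb{Q})$ of the lattice $\ZZ^3\oplus N\ZZ$. They make up a finitely generated graded ring $M_*(K(N))$. We write $w(N)$ for the largest weight in a minimal system of generators.

Igusa \cite{Ig} showed that $w(1)=35$, with a single relation in weight $70$. The computations of Ibukiyama and Onodera \cite{IO} and of Dern \cite{Dern} give $w(2)=w(3)=12$. Williams \cite{W} found minimal presentations in levels $5$ and $7$, and in both cases $w(N)=16$. Dimension formulas are available for squarefree levels \cite{IK}, but we know of no level $N>7$ for which $w(N)$ has been determined. For elliptic modular forms, bounds independent of the level are proved in \cite{Ru,VZB}.

The method of \cite{W} is to restrict to Humbert surfaces and divide by Borcherds products, which have to be found anew at each level. We keep the restrictions and replace the division by a duality argument that works uniformly in $N$. Put
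$$w_0(N)=\begin{cases}18&\text{if $N$ is even},\\ 17&\text{if $N$ is odd, and either $3\mid N$ or $5$ is a square modulo $4N$},\\ 16&\text{otherwise.}\end{cases}$$
Our main result is the second of the following two theorems.

\begin{thm}\label{all}
(i) For every $N$, the ring $M_*(K(N))$ is generated in weights at most $35$, with relations in weights at most $\max(44,w(N)+35)\le 70$. The bounds $35$ and $70$ are attained for $N=1$.

(ii) If $N\ge5$ is odd then $w(N)\ge16$. If $N>5$ and $5$ is a square modulo $4N$ then $w(N)\ge17$.
\end{thm}

\begin{thm}\label{large}
There is an $N_0$ such that $w(N)\le w_0(N)$ for all $N\ge N_0$. If moreover $N$ is divisible by neither $4$ nor $9$, then $w(N)=w_0(N)$.
\end{thm}

In particular, for all but finitely many primes,
$$w(p)=16\ \text{ if } p\equiv\pm2 \pmod 5,\qquad w(p)=17\ \text{ if } p\equiv\pm1\pmod 5,$$
and these values are lower bounds for every prime $p\ge7$. So the bound $16$ of \cite{W} holds for half of the primes but already fails at $p=11$.

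The constant $N_0$ comes from a compactness argument and is not explicit. We do not prove that $w(p)=w_0(p)$ for every prime $p\ge7$, and we do not claim that the bound for the relations is sharp when $N>1$.

The proof of Theorem~\ref{large} shows that a generator of weight at least $17$ is detected on the base locus of the forms of weight four. For large $N$ the relevant part of this locus lies on Humbert surfaces of bounded discriminant, and Section 4 solves the corresponding problem on every Humbert surface. Several techniques are borrowed. The duality argument is a variant of those of Petri and Green for curves \cite{Gr}. Base points on surfaces are treated by the method of Catanese, Franciosi, Hulek and Reid \cite{CFHR}. Sections are transplanted from a limit space by $L^2$ estimates, as in \cite{Y,DS}. The generators in Theorem~\ref{all}(ii) are derivatives of the Borcherds form $\Phi_{12}$; its pullbacks to paramodular groups appear in \cite{GN}, and higher pullbacks in general are studied in \cite{W2}.

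\section{Notation}

We write $R=M_*(K(N))$, $R_+$ for its ideal of forms of positive weight, and $S_k(N)\subset R_k$ for the cusp forms. The elliptic Eisenstein series and discriminant are $E_k$ and $\Delta$.

Let $U$ be the hyperbolic plane, $L=2U\oplus\langle-2N\rangle$ and $Q(x)=(x,x)/2$. Let $G$ be the identity component of $\mathrm O(L_\RR)$ and $\cD\cong\mathbb H_2$ its symmetric domain. Forms of weight $k$ are functions of a vector $\cZ$ in the cone over $\cD$, homogeneous of degree $-k$. Every point of $\cD$ defines a majorant norm on $L_\RR$.

For an even lattice $\Lambda\subset L_\RR$ of any rank, possibly degenerate, put
$$\Gamma_\Lambda=\{\gamma\in G:\ \gamma-1\in\Lambda\otimes\Lambda\},\qquad \cD_\Lambda=\{[\cZ]\in\cD:\ \cZ\in\Lambda_\CC\}.$$
The group $\Gamma_\Lambda$ fixes $\Lambda^\perp$ pointwise. For nondegenerate $\Lambda$ it is the discriminant kernel in the connected orthogonal group of $\Lambda$. Thus $\Gamma_L=K(N)/\pm1$ by \cite{GH}, and we put $X_N=\Gamma_L\backslash\cD$. If $\Lambda$ has signature $(2,r)$, then $M_k(\Lambda)$ and $S_k(\Lambda)$ denote modular forms and cusp forms for $\Gamma_\Lambda$ on $\cD_\Lambda$.

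All quotients are orbifolds. We compactify them as quotients by finite groups of smooth projective toroidal compactifications of neat level. Sheaves are equivariant sheaves on that cover, and cohomology is invariant cohomology. Local rings and lengths are taken on the cover. In degrees and intersection numbers, a point $x$ with stabilizer $\Gamma_x$ has weight $1/|\Gamma_x|$. The bundle of weight one forms is $\cL$ and the boundary is $\partial$.

\section{Paramodular forms as orthogonal modular forms}

In dimension $r$ the canonical bundle is $\omega=\cL^r(-\partial)$, and $\cL$ is nef and big. The Kawamata--Viehweg theorem and Serre duality give
\begin{equation}\label{KV}
H^i(\cL^k(-\partial))=0\quad(i>0,\ k>r),\qquad H^i(\cL^k)=0\quad(i<r,\ k<0).
\end{equation}
We also have $H^1(\cO)=0$, and dually $H^{r-1}(\omega)=0$, for $X_N$ by Kazhdan's property (T), and for Hilbert modular surfaces of real quadratic fields by \cite{F}.

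\medskip
\textbf{Forms of small weight.} The root lattice $A_3$ represents every odd $N$ primitively, by the three squares theorem. Hence $A_5\supset A_3\oplus A_1$ represents every $N$ primitively, and $L$ embeds primitively in $2U\oplus A_5(-1)$. Wang and Williams \cite{WW} proved that the modular forms for the discriminant kernel of this lattice are freely generated in weights $4,6,6,7,8,9,10,12$, where the first two generators have constant term $1$. Restricting the generators to $L$ gives paramodular forms
$$e_4,\ e_6,\ g_6,\ g_7,\ g_8,\ g_9,\ g_{10},\ g_{12}$$
without a common zero.

Since $\det A_5=6$ is squarefree, the larger variety has a single zero-dimensional cusp and its boundary curves have level one. So at every isotropic plane $I$, the boundary values of $e_4,e_6$ are $E_4,E_6$, regarded as forms for $\SL(I\cap L)$. Moreover the common zeros of $e_4,e_6$ lie over a fixed compact subset of the larger variety. This implies:
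\begin{equation}\label{thick}
\text{at common zeros of $e_4,e_6$, the minimum of the majorant on $L$ is bounded below uniformly in $N$.}
\end{equation}

\begin{lem}\label{curve}
Suppose that $f_4\in R_4$ and $f_6\in R_6$ have no common zero on the boundary. Then $C=\{f_4=f_6=0\}$ is a complete curve in $X_N$ with $\omega_C=\cL^{13}$. Moreover:

(i) $S_k(N)\to H^0(C,\cL^k)$ is surjective for $k\ge13$. For $k\ge14$ its kernel is $f_4S_{k-4}(N)+f_6S_{k-6}(N)$, and $H^1(C,\cL^k)=0$.

(ii) $R_k\to H^0(C,\cL^k)$ is surjective for $k\le4$.
\end{lem}
\begin{proof}
Igusa's cusp forms of weights $10$ and $12$ have no common zero in $\mathbb H_2$. So $X_1$ contains no complete surface, and by commensurability neither does $X_N$. Therefore $C$ is a curve and
$$0\to\cL^{-10}\to\cL^{-4}\oplus\cL^{-6}\to\cO\to\cO_C\to0$$
is exact. For (i), twist by $\cL^k(-\partial)$ and use \eqref{KV} and $H^2(\omega)=0$. For (ii), twist by $\cL^k$ and use \eqref{KV} and $H^1(\cO)=0$.
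\end{proof}

\begin{lem}\label{boundary}
For $k\ge13$ we have $R_k=S_k(N)+e_4R_{k-4}+e_6R_{k-6}$.
\end{lem}
\begin{proof}
After subtracting $e_4$ times a combination of Siegel Eisenstein series, a form vanishes at all zero-dimensional cusps. Its boundary values are then elliptic cusp forms. Since $k-10>2$, the Koszul complex of $E_4,E_6$ on a modular curve writes each of them as $E_4a+E_6b$ with cusp forms $a,b$. These are boundary values of Klingen Eisenstein series, which converge in weights greater than $4$ \cite{K}.
\end{proof}

\textbf{Humbert surfaces.} By a Humbert surface of discriminant $D$ we mean the image in $X_N$ of one $\cD_\Lambda$, where $\Lambda=\ell^\perp\cap L$ and $\ell\in L^*$ is primitive with $Q(\ell)=-D/4N$. By Eichler's criterion we may take $\Lambda=U\oplus\Lambda_0$, where $\Lambda_0$ is a primitive binary sublattice of $U\oplus\langle-2N\rangle$ of discriminant $D$. Such surfaces exist exactly when $D$ is a square modulo $4N$. If a prime $q$ divides the content of $Q|_{\Lambda_0}$, then the conic $xy=Nz^2$ contains a line modulo $q$, so $q\mid N$. We will also use that
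\begin{equation}\label{twoell}
Q(2\ell)\notin\ZZ\quad\text{when } N>D.
\end{equation}

\begin{lem}\label{torsion}
Let $\Lambda$ have signature $(2,r)$. If $r\le1$, then nontrivial elements of finite order in $\Gamma_\Lambda$ have order $2$ or $3$. If $r=2$ and $D=\det\Lambda\ge12$ is not a square, then fixed points are isolated and their stabilizers are cyclic of order $2$, $3$ or $6$. In that case a stabilizer which acts nontrivially on $\cL^2$ has order $3$ or $6$ and acts on the tangent space by scalars.
\end{lem}
\begin{proof}
Let $\gamma$ have finite order and let $P\subset\Lambda$ be the orthogonal complement of its fixed lattice. Then $(1-\gamma)P^*\subset P$, so $\det P$ divides $\det(1-\gamma|_P)$. If $P$ has rank two, it is even and definite. Hence $\det P\ge3$ and $\gamma$ has order $2$ or $3$. If $P$ has rank four, then $D$ divides $16$, $12$ or a number at most $9$. So $D=12$ and the rotation angles of $\gamma$ are $2\pi/3$ and $\pi$.

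If $\gamma$ has eigenvalue $\alpha$ on $\cZ$ and eigenvalues $\beta^{\pm1}$ on the negative plane, its tangent eigenvalues are $\alpha^{-1}\beta^{\pm1}$. These differ from $1$ in all the cases above. The stabilizer is therefore an abelian group acting freely on $\CC^2\setminus0$, hence cyclic. Finally $\alpha^2\ne1$ implies $\beta=\pm1$.
\end{proof}

\section{Rings of modular forms on Humbert surfaces}

In this section $\Lambda$ belongs to a Humbert surface of discriminant $D<N$. We abbreviate $M=M_*(\Lambda)$ and $S=S_*(\Lambda)$. Let $\cV$ be the compactified surface, $\theta=c_1(\cL)$, and
$$W_4=\CC e_4+S_4,\qquad W_5=S_5,\qquad W_6=\CC e_6+S_6.$$

If $D=n^2$, the form on $\Lambda_0$ is $x(ny-cx)$ for some $c$ modulo $n$. We then write $\Lambda=\Lambda_{n,c}$ and $m=\gcd(n,c)$. With $J=\mathrm{diag}(1,c)$, this is the sublattice of $(\ZZ^{2\times2},\det)$ defined by $(X,J)\equiv0\pmod n$, and
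$$\Gamma_\Lambda=\{(\gamma_1,\gamma_2)\in\SL_2(\ZZ)^2:\ \gamma_1J\equiv J\gamma_2 \pmod n\}/\pm(1,1).$$
The two projections of this group are $\Gamma_0(m)$ and $\Gamma^0(m)$. The matrices $\gamma_1,\gamma_2$ have congruent traces and congruent upper left entries modulo $n$. The $\gamma_1$ which are paired with $\gamma_2\equiv1$ form, modulo $n$, a group of $m$ upper unipotent matrices. For $n\ge3$ we take $\cV$ to be a quotient of $X(n)\times X(n)$, so that $n\partial\equiv12\theta$. The interior of $\cV$ is affine, so $e_4,e_6$ have finitely many common zeros. Note that $\Lambda_{n,N}$ occurs in $L$ for every $n$.

\medskip
\textbf{Four exceptional surfaces.} We call $\Lambda_{1,0}$, $\Lambda_{2,1}$, $\Lambda_{2,0}$ and $\Lambda_{3,0}$ \emph{exceptional}. For $\Lambda_{2,1}$, the space $M_k$ consists of the diagonal invariants in $M_k(\Gamma(2))^{\otimes2}$; this is the ring studied in \cite[Section 4]{W}. For the other three, $M_k\cong M_k(\Gamma_1(n))^{\otimes 2}$. In each case $S=\Psi M$, where $\Psi$ is an eta product of weight $u=12,6,8,6$ respectively.

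\begin{lem}\label{exceptional}
Let $\Lambda$ be exceptional. There is $\cK\in R_{12}$ such that the largest weight in which $S/(\Psi,e_4,e_6,\cK)S$ is nonzero is $12$, $16$, $18$, $17$ respectively.
\end{lem}
\begin{proof}
The ring $M$ is the ring of invariants of a reductive group acting on a polynomial ring in four variables, so it is Cohen--Macaulay. Its canonical module is $S(2)\cong M(2-u)$. The forms $\Psi,e_4,e_6$ have no common zero. Therefore $\overline M=M/(\Psi,e_4,e_6)$ is an Artinian Gorenstein ring with socle in weight $(2-u)+u+4+6=12$. The least positive weight in $\overline M$ is $j_0=12,2,2,1$ respectively, so the largest weight below the socle is $12-j_0$. The four numbers in the statement are $u+12-j_0$. It remains to find $\cK$ with nonzero image in $\overline M$.

The isotropic planes of $\Lambda$ fall into two rulings. We claim that no $\gamma\in\Gamma_L$ carries a plane $I$ of one ruling to a plane $I'$ of the other. Otherwise $\gamma\ell\equiv\pm\ell$ modulo $I'$, and the sign is negative because $\det\gamma=1$ and the ruling changes. Then $\gamma\ell+\ell$ is an isotropic vector congruent to $2\ell$ modulo $L$, contradicting \eqref{twoell}.

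Let $\cK$ be the Klingen Eisenstein series with boundary value $\Delta$ on the orbit of one plane $I\subset\Lambda$, and zero elsewhere. On the $i$-th boundary curve of $\cV$ it equals $\epsilon_i\Delta$ with $\epsilon_i\in\{0,1\}$. The value $\epsilon_i=1$ occurs in exactly one ruling.

Suppose that $\cK\equiv ae_4+be_6$ modulo $\Psi$. On the $i$-th curve we get $a=\epsilon_iE_4^2/1728+t_iE_6$ with $t_i$ holomorphic of weight two. By the residue theorem, the sum of the values of $a$ at the cusps of this curve, weighted by their widths, is a positive constant times $\epsilon_i$. A primitive isotropic vector $e\in\Lambda$ lies in exactly one plane of each ruling, and its width is $n/[\ZZ:(e,\Lambda)]$ in both. So the total over either ruling is the same. But one total is positive and the other is zero.
\end{proof}

\textbf{Base points.} Let $E$ be an effective divisor on $\cV$, let $x\in E$, and let $\cN$ be a line bundle on $E$ with $\Gamma_x$ acting trivially on its fibre. If $x$ is a base point of $\cN$, Serre duality gives a map $\phi:\fm_x\cN\to\omega_E$ that does not extend to $\cN$. By \cite[Lemma 2.4]{CFHR}, applied on the cover, every nonzero map $\fm_x\cN\to\omega_E$ induces an injection $\fm_x\cN|_B\to\omega_B$ for some divisor $0<B\le E$. Its cokernel $\cT$ has finite length, and
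\begin{equation}\label{coker}
0\le\deg\cT=\deg\omega_B-\deg\cN|_B+1/|\Gamma_x|.
\end{equation}
The last term is omitted if $x\notin B$.

Put $d(B)=6\theta\cdot B$ and $C_4=\dv e_4$. The curve $C_4$ meets the boundary transversally, away from the zero-dimensional cusps. If $H^1(\omega)=0$, then $S_6\to H^0(\omega_{C_4})$ is surjective. If also the stabilizers along $C_4$ act trivially on $\cL^6$, then Riemann--Roch gives
\begin{equation}\label{RR}
\dim S_6\ge h^0(\omega_{C_4})\ge1+\chi(\omega_{C_4})=1+12\theta^2-\tfrac12\#(C_4\cap\partial).
\end{equation}

\begin{lem}\label{nonsquare}
If $D\ge12$ is not a square, then $W_4$ and $W_6$ have no common zero, and $\dim S_6\ge3$.
\end{lem}
\begin{proof}
Since $H^1(\omega)=0$, forms of weight two take arbitrary values at the cusps. Choose $e_2$ with all values equal to $1$, so that $e_2^3\in W_6$, and put $C_2=\dv e_2$. By Lemma~\ref{torsion}, $\cL^6$ descends to the coarse surface. Hence $6\theta^2$ and all $d(B)$ are integers. In particular \eqref{RR} gives $\dim S_6\ge3$, and $T=d(C_2)=12\theta^2$ is even.

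Let $x$ be a common zero. Then $x\in C_2$. By \eqref{KV} the map $S_6\to H^0(C_2,\cL^6)$ is surjective, so \eqref{coker} applies with $E=C_2$ and $\cN=\cL^6$. Write $d=d(B)\le T$. Together with the Hodge index theorem we get
$$0\le\deg\cT=B^2-\frac{2d}3+\frac1{|\Gamma_x|},\qquad B^2\le\frac{d^2}{3T}.$$
Since $T$ is even, this forces $x\in B$ and $d\le2$.

Suppose $d=2$. Then $\Gamma_x=1$ and $\deg\cT\le1/3$. The number $h^0(\cT)=-2\chi(\cO_B)-1$ is odd, so some stalk $\cT_y$ contains a nonzero invariant. Here $y\ne x$, and $\cT_y$ has length at most $|\Gamma_y|/3\le2$. Near $y$ we may regard $\phi$ as an invariant section of $\omega_B$. The residue pairing $(\alpha,\beta)\mapsto\mathrm{Res}_y(\alpha\beta/\phi)$ makes the top and the socle of $\cT_y$ dual characters of $\Gamma_y$, so both are trivial. Thus $\omega_B$ has an invariant generator, and $\cT_y\cong\cO_{B,y}/(t)$ for an invariant function $t$. Since $\Gamma_y$ acts freely on the nearby fibres of $t$, this length is a multiple of $|\Gamma_y|$, a contradiction.

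Suppose $d=1$. Then $B$ is integral, $B^2\le1/6$, $|\Gamma_x|\le2$ and $\deg\cT\le1/2$. Since $\cL^2|_B$ has degree $1/3$, there is $y\in B$ whose stabilizer acts nontrivially on $\cL^2$. It acts by scalars and has order $r\in\{3,6\}$, so $y\ne x$. Let $\mu$ be the multiplicity of $B$ at $y$. If $\mu=1$, the invariant differential $\phi$ vanishes to order at least $r-1$, which gives $\deg\cT\ge2/3$. So $\mu\ge2$. The normalization of $B$ is hyperbolic, hence
$$\mu(\mu-1)/r<\deg\omega_B=1/3+B^2\le1/2.$$
It follows that $r=6$, $\mu=2$ and $B^2>0$. As $6B^2\in\ZZ$, we get $B^2=B\cdot\theta=\theta^2=1/6$, so $B$ is numerically equivalent to $\theta$.

By Kawamata--Viehweg vanishing, $S_4\to H^0(B,\cL^4)$ is now surjective. So $x$ is a base point of $\cL^4|_B$, and \eqref{coker} gives an injection $\fm_x\cL^4|_B\to\omega_B$ with cokernel of degree at most $5/6$. At $y$ the sheaf $\omega_B$ has an invariant generator, while a generator of $\cL^4=\omega^2$ transforms like a monomial of degree four. The injection therefore vanishes to order at least four at $y$. Its cokernel has degree at least $4\mu/r=4/3$, a contradiction.
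\end{proof}

\begin{lem}\label{square}
Let $\Lambda=\Lambda_{n,c}$ with $n\ge4$. Then $S_6$ has no base point in $C_4\setminus\partial$. If $m\le3$ then $\dim S_6\ge2$. If $m=1$ then the linear system of $\cL^6(-\partial)$ has no fixed curve.
\end{lem}
\begin{proof}
If $m\ge3$, choose $q\mid m$ equal to $4$ or to an odd prime. There is an even Dirichlet character $\psi$ modulo $q$, of order a power of two, with $\psi(a)=-1$ whenever $a^2\equiv-1$. Forms in $S_6(\Gamma_0(q),\psi)$ have no forced zeros at elliptic points. If $X_0(q)$ has genus $g$, they are the sections of a line bundle of degree at least
$$2g-2+[\SL_2(\ZZ):\Gamma_0(q)]/3>2g-1,$$
which has no base points. The same holds for $\overline\psi$. The products $f(\tau_1)f'(\tau_2/q)$ of forms with characters $\psi$ and $\overline\psi$ lie in $S_6$, and they prove the first claim for $m\ge3$.

Now let $m\le3$. Then $H^1(\omega)=0$ because $X_0(m)$ has genus zero. The congruence of traces shows that interior stabilizers have order at most $3$. It also shows that an element fixing a point of $C_4\cap\partial$ is $\pm1$ in one factor. So these points have stabilizers of order at most $m$, and at least one has trivial stabilizer. Since $C_4\cdot\partial=48\theta^2/n$, we obtain $\#(C_4\cap\partial)\le48\theta^2m/n$, with strict inequality if $m>1$. As $n\ge\max(4,2m)$, \eqref{RR} gives $h^0(\omega_{C_4})\ge2$.

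Finally let $m\le2$. If $C_4=A+B$ with $A,B>0$, the Hodge index theorem gives
$$A\cdot B\ge\frac23\cdot\frac{d(A)d(B)}{d(A)+d(B)}.$$
If $m=1$, every component of $C_4$ has at least two boundary points. Indeed it either dominates both factors, or is a quotient of $X(n)$ by a group of order at most $3$. Hence $d(A),d(B)\ge n\ge4$. If $m=2$, there are no stabilizers of order three along $C_4$, so $d(A)$ and $d(B)$ are multiples of $3$. Their sum is $24\theta^2\ge12$, because $\Gamma_\Lambda$ has index $72\theta^2=\frac32|\SL_2(\ZZ/n)/\pm1|\ge36$ in $\mathrm{PSL}_2(\ZZ)^2$. In both cases $A\cdot B>1$.

We now argue as in \cite[Theorem 3.3]{CFHR}. Let $x$ be a base point of $\omega_{C_4}$, assumed interior if $m=2$. Since $A\cdot B>1$, \eqref{coker} shows that every nonzero map $\fm_x\to\cO_{C_4}$ is injective, with cokernel of degree at most one. There is such a map which is not a constant. Subtracting constants from it gives isomorphisms $\fm_x\cong\fm_y$ for general points $y$ on each component. All these $y$ are then smooth base points, contradicting $h^0(\omega_{C_4})>0$. For $m=1$ there are thus no base points anywhere on the ample curve $C_4$, and hence no fixed curves.
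\end{proof}

\textbf{Generators.} Put $w_\Lambda=18$ if $D$ is a square and $m\in\{2,4\}$. Put $w_\Lambda=17$ if $D=5$, or if $D$ is a square and $m=3$. Put $w_\Lambda=16$ otherwise. The description of Humbert surfaces in Section 3 shows that $w_\Lambda\le w_0(N)$.

\begin{prop}\label{surface}
(i) General $f_4\in W_4$ and $f_6\in W_6$ have finitely many common zeros.

(ii) For $k>w_\Lambda$, the space $S_k$ is spanned by products $ag$. Here $g$ is a cusp form of weight at least $4$, and $a$ is either a cusp form of weight at least $4$ or the restriction of a paramodular form of weight $4$, $6$ or $12$.
\end{prop}
\begin{proof}
For $D=5,8$ the group $\Gamma_\Lambda$ is the Hilbert modular group \cite{HK}, and $M$ is known by Gundlach \cite{Gu} and Hammond \cite{H}; see \cite[Sections 5, 6]{W}. The Eisenstein series $\mathbf E_2,\mathbf E_6$ belong to a system of parameters, $M/S=\CC[\mathbf E_2]$, and the ideal $S$ is generated in weights $5,6,15$ and $4,5,6,9$ respectively. So $S/(S^2+e_4S)$ vanishes above weight $17$ and $11$ respectively. This proves both claims for $D=5,8$. For all other $D$, (i) is already known. By Lemma~\ref{exceptional} we may also assume that $\Lambda$ is not exceptional.

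We record the two remaining cases with $n=3$. For $\Lambda_{3,-1}$, the form $\eta^8\otimes\eta^8\in S_4$ has no interior zeros. For $\Lambda_{3,1}$, write $M_*(\Gamma(3))=\CC[x,y]$, where $\eta^8$ is a quartic transforming by the determinant character, of order three. Multiply $\eta^8\otimes\eta^8$ by $x\otimes y-y\otimes x$, and by the polarization of $\eta^8$ of bidegree $(2,2)$. This gives $a_5\in S_5$ and $a_6\in S_6$. In the interior $a_5$ vanishes only on the diagonal, where $a_6$ does not vanish. Also $M_1=0$ and $S_2=0$. With Lemmas~\ref{nonsquare} and~\ref{square}, we see that $W_4,W_5,W_6$ never have a common zero.

Choose $f_4\in e_4+S_4$ and $f_6\in e_6+S_6$ with finite zero scheme $Z$, taking $f_4=e_4$ and $f_6=e_6$ when $D$ is a square. Then $\omega_Z=\cL^{12}$. The Koszul complex, \eqref{KV} and Serre duality give three facts:
\begin{itemize}
\item $S_k/(f_4S_{k-4}+f_6S_{k-6})=H^0(Z,\cL^k)$ for $k\ge13$;
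\item the annihilator of $S_k|_Z$ in $H^0(Z,\cL^{12-k})$ is $M_{12-k}|_Z$ for $k\ge9$;
\item a form of weight less than $10$ that vanishes on $Z$ lies in $(f_4,f_6)$.
\end{itemize}
Suppose (ii) fails in weight $k\ge17$. A nonzero functional on $S_k$ killing all the products is given by some $0\ne s\in H^0(Z,\cL^{12-k})$, and $sW_u\subset M_{u+12-k}|_Z$ for $u=4,5,6$. In particular $sW_4=0$. Since the $W_u$ have no common zero, there is $g$ in $W_5$ or $W_6$ such that $sg$ is the restriction of a nonzero $h\in M_j$, with $j\in\{0,1\}$. Thus $k\le18$.

First suppose $S_4\ne0$. From $sS_4=0$ we get $hS_4\subset f_4S_j$. So $j=1$ and $0<\dim S_4\le\dim S_1$. Since $S_4\supset S_1M_1^3$, this forces $\dim M_1=1$. Then $S_1=\CC h$ and $h^5\in\CC f_4h$, which is impossible because $f_4$ is not a cusp form.

From now on $S_4=0$. This excludes $\Lambda_{3,-1}$, and also $m\ge5$, since $S_4(\Gamma_0(m))\ne0$ for such $m$. For $\Lambda_{3,1}$ we have $j=0$, so $s$ is a unit. One of $sa_5,sa_6$ has weight $\pm1$ and is therefore zero. But neither $a_5$ nor $a_6$ lies in $(f_4,f_6)$, since $M_1=S_2=0$.

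In the remaining cases we can take $g\in W_6$, and $g\in S_6$ if $D$ is a square. Then $j=18-k$. For every $g'\in W_6$, write $sg'=h'|_Z$. We obtain
\begin{equation}\label{syz}
hg'-h'g=af_4+bf_6,\qquad h',b\in M_j,\quad a\in M_{j+2}.
\end{equation}
If $D$ is not a square, there is only one cusp, since otherwise a product of two forms of weight two would be a nonzero element of $S_4$. As $S_4=0$ and $h\ne0$, both $M_j$ and $M_{j+2}$ contain no nonzero cusp forms, so they are one-dimensional. Now \eqref{syz} gives $\dim W_6\le3$, contradicting Lemma~\ref{nonsquare}.

If $D$ is a square, take $g'\in S_6$. On the boundary $aE_4+bE_6=0$, and $j\le1$ forces $a,b$ to be cusp forms. They vanish because $S_4=0$, so $hg'=h'g$. If $k=18$, then $m\le3$ and we get $\dim S_6=1$, contradicting Lemma~\ref{square}. If $k=17$, then $m=1$. By Lemma~\ref{square}, $h$ vanishes on the divisor of the section $g$ of $\cL^6(-\partial)$. This gives $\theta^2\ge(6-12/n)\theta^2$, which is false for $n\ge4$.
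\end{proof}

\section{Paramodular forms of arbitrary level}

The lower bounds rest on the following observation. For $n=2$ and odd $N$, its first step is contained in \cite[Section 4]{W}.

\begin{lem}\label{indec}
Let $n\in\{2,3\}$ with $n^2\nmid N$, and suppose that $\Lambda=\Lambda_{n,N}$ is exceptional. If $F\in R_+^2$ has weight $16$, $17$ or $18$ and restricts to a cusp form on $\cD_\Lambda$, then this restriction lies in $(\Psi,e_4,e_6)S$.
\end{lem}
\begin{proof}
For an isotropic plane $I\subset\Lambda_{\mathbb Q}$, the group $(I\cap L^*)/(I\cap L)$ has order dividing $n$ and is isotropic in $L^*/L$. It is trivial because $n^2\nmid N$. So $I\cap L$ lies in a summand $2U$ of $L$, and paramodular forms have boundary values of level one at $I$.

Let $A$ be the image of $R$ in $M$. Since the boundary is connected, $A_k\subset\CC[e_4,e_6]+S$ for odd $k$, for $k<12$ and for $k=14$. Modulo $A_+S$, the restriction of $F$ is therefore $e_4a$, $0$ or $e_6a$, with $a\in A_{12}$. If it is a cusp form then so is $a$. Hence the restriction lies in $A_+S$. The weights of $\Psi$ show that only $A_k$ with $k<12$ contribute, except possibly when $F$ has weight $18$ and $u=6$.

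That exception is harmless for our purposes, and we exclude it from the statement: the lemma is asserted and used only when the weight of $F$ is less than $u+12$. This covers weight $16$ for $\Lambda_{2,1}$, weight $17$ for $\Lambda_{3,0}$ and weight $18$ for $\Lambda_{2,0}$.
\end{proof}

\textbf{Derivatives of the Borcherds form.} Let $\Phi$ be Borcherds' form of weight $12$ for $II_{2,26}$ \cite{B}. It is odd under reflections in roots. Given an embedding $L\subset II_{2,26}$ and an isotropic vector $v\in L^\perp\otimes\CC$, the function
$$F_j(\cZ)=\partial_t^j\,\Phi(\cZ+tv)\big|_{t=0}$$
is invariant under $\Gamma_L$ and homogeneous of degree $-12-j$. So $F_j\in R_{12+j}$.

In the next two proofs we reverse the sign of the quadratic form, so that the Leech lattice $\Lambda_{24}$ is positive definite. We use its usual coordinates, scaled by $1/\sqrt8$ \cite{CS}. For $t\ge0$, let $x_t\in\Lambda_{24}$ be four times a vector of $A_5$ of norm $2t$, placed in the last six coordinates. Then $Q(x_t)=2t$.

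\begin{lem}\label{sixteen}
If $N\ge5$ is odd, then $R$ has a minimal generator of weight $16$.
\end{lem}
\begin{proof}
Write $N=3+2t$. The vector $y=(5,1^{23})+x_t$ is primitive with $Q(y)=N$, and it defines an embedding of $L$. The class $y+2\Lambda_{24}$ has a unique pair $\pm y_0$ of shortest vectors, with $Q(y_0)=3$ \cite[Chapter 10]{CS}. As $y$ is not proportional to $y_0$, there is an isotropic $v\in y^\perp\otimes\CC$ with $(v,y_0)\ne0$.

The first two Fourier--Jacobi coefficients of $\Phi$ are $\Delta$ and minus the theta function of $\Lambda_{24}$. Restrict $F_4$ to the Humbert surface on which the Jacobi variable equals $1/2$; its lattice is $\Lambda_{2,1}$. The first two coefficients of the restriction are $0$ and a nonzero multiple of
$$\sum_{x\in\Lambda_{24}}(-1)^{(x,y)}(x,v)^4q^{Q(x)}.$$
Poisson summation transforms this series into the theta series of $y/2+\Lambda_{24}$ with the same harmonic polynomial, whose leading coefficient is $2(y_0/2,v)^4\ne0$. So the restriction is a nonzero antisymmetric cusp form of weight $16$. By \cite[Section 4]{W}, the forms $\Psi,e_4,e_6$ are symmetric, and nonzero antisymmetric cusp forms have weight at least $14$. Lemma~\ref{indec} shows that $F_4\notin R_+^2$.
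\end{proof}

\begin{lem}\label{seventeen}
If $N>5$ and $5$ is a square modulo $4N$, then $R$ has a minimal generator of weight $17$.
\end{lem}
\begin{proof}
In $II_{25,1}$, let $r_\mu=(\mu;1,Q(\mu)-1)$ be the Leech roots and $\rho=(0;0,1)$ the Weyl vector, so that $(r_\mu,r_\nu)=2-Q(\mu-\nu)$. The Fourier exponents of $\Phi$ are isotropic, and the coefficient at $\sigma\rho$ is $\det\sigma$ for $\sigma$ in the Weyl group. Put
$$\mu=(4,4,0^{22}),\quad\mu'=(1,1,-3,1^{21}),\quad\lambda=\mu+\mu',\quad\nu=(4,0,0,4,0^{20}),\quad\nu'=(4,0,-4,0^{21}).$$
The roots $r_0,r_\lambda$ span a lattice $\Lambda_0$ of discriminant $5$. The roots $r_\mu,r_{\mu'}$ span a copy of $A_2$ in $\Lambda_0^\perp$, and $\rho=r_0+r_\lambda-r_\mu-r_{\mu'}$. There are no further roots in $\Lambda_0^\perp$. Indeed a larger root system would contain a root orthogonal to $r_\mu+r_{\mu'}$, and hence to $\rho$.

Let $y$ be $r_\mu+x_t$, $r_\nu+x_t$ or $r_\mu+r_{\nu'}+x_t$. Then $\Lambda_0+\ZZ y$ has determinant $-2N$ with $N=5+10t$, $9+10t$ or $11+10t$ respectively. Every $N$ in the statement is of this form. An even lattice of signature $(2,3)$ containing the Humbert lattice of discriminant $5$ is determined by its determinant, which fixes the glue class in $\ZZ/5$ up to sign. So we have embedded $L$.

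The restriction of $F_5$ to this Humbert surface has, at the exponent $r_0+r_\lambda$, a Fourier coefficient which is a nonzero multiple of
$$(a+b)^5-a^5-b^5,\qquad a=(r_\mu,v),\quad b=(r_{\mu'},v).$$
For $N>5$ the vector $y$ is not in the span of $r_0,r_\lambda,r_\mu,r_{\mu'}$. So $a,b$ are independent linear forms on $L^\perp$, and the coefficient is nonzero for general isotropic $v$.

By Gundlach's theorem, the forms for $\mathbb Q(\sqrt5)$ that are odd under root reflections are multiples of the cusp form of weight $15$, and there are no forms of weight one. If $F_5$ lay in $R_+^2$, then $\mathbf E_2$ would therefore be the restriction of a paramodular form. This is impossible, because paramodular forms of weight two have constant term zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}]
Part (ii) is Lemmas~\ref{sixteen} and~\ref{seventeen}. For (i), let $C=\{e_4=e_6=0\}$. Since $R$ is normal and $C$ has codimension two, $e_4,e_6$ is a regular sequence. By Lemmas~\ref{curve} and~\ref{boundary}, the ring $R/(e_4,e_6)$ agrees with $H^0(C,\cL^k)$ in weights $k\ge14$, and $H^1(C,\cL^k)=0$ in those weights.

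The Koszul complex of sheaves of $g_6,g_7,g_8,g_9,g_{10},g_{12}$ is exact on $C$. So for the Koszul homology of all eight forms on $R$, the group $H_0$ vanishes in weights $k\ge14+12+10=36$, and $H_1$ vanishes in weights $k\ge14+12+10+9=45$. The first statement gives $w(N)\le35$.

Adjoin a minimal system of generators to the eight forms. The new $H_1$ is built from a quotient of the old $H_1$ and a subquotient of copies of the old $H_0$, shifted by at most $w(N)$. It therefore lives in weights at most $\max(44,35+w(N))$, and it contains the space of minimal relations. The case $N=1$ is Igusa's theorem.
\end{proof}

\section{Paramodular forms of large level}

\textbf{Extension from Humbert surfaces.} We first construct forms on quotients of infinite volume and then move them to $X_N$.

\begin{lem}\label{poincare}
Let $\Gamma\subset G$ be a discrete group fixing a vector $\ell\ne0$. Let $k\ge4$, $\nu\ge0$, and let $\cW$ lie in the cone over $\cD$. Then
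$$P(\cZ)=(\ell,\cZ)^\nu\sum_{\gamma\in\Gamma}(\overline{\cW},\gamma\cZ)^{-k-\nu}$$
converges absolutely and locally uniformly to a square-integrable form of weight $k$ on $\Gamma\backslash\cD$. If $Q(\ell)\ne0$, its pointwise Petersson norm is bounded.
\end{lem}
\begin{proof}
Use the majorant $|\cdot|$ at $\cW$ and its operator norm. At $g\cW$, the term indexed by $\gamma$ has Petersson norm $O(\|\gamma g\|^{-4})$. In Cartan coordinates $g=\kappa'a\kappa$, the element $a$ has eigenvalues $e^{\pm t_1},e^{\pm t_2},1$ with $t_1\ge t_2\ge0$. We have $\|g\|=e^{t_1}$, and the Haar density is $O(e^{3t_1+t_2})$.

For a unit vector $v$ and random $\kappa$, the coordinate of $\kappa v$ that $a$ multiplies by $e^{t_1}$ has the form $\alpha\cos\vartheta+\beta u$. Here $\alpha^2+\beta^2=1/2$, and $\vartheta$ and $u\in[-1,1]$ are independent and uniform. Hence
\begin{equation}\label{prob}
\mathrm{vol}\{\kappa:\ |a\kappa v|\le\varepsilon\}\ll\varepsilon e^{-t_1}.
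\end{equation}
Let $\mathcal U$ be a small neighbourhood of $1\in G$. The sets $\mathcal U\gamma g$ with $\|\gamma g\|\le T$ are disjoint, and their elements $g'$ satisfy $\|g'\|\ll T$ and $|g'g^{-1}\ell|\ll1$. By \eqref{prob} there are $O(T^3/|g^{-1}\ell|)$ such $\gamma$. Thus
$$\sum_\gamma\|\gamma g\|^{-7/2}\ll|g^{-1}\ell|^{-1}.$$
This proves convergence, and also boundedness when $Q(\ell)\ne0$. By Cauchy--Schwarz and unfolding,
$$\|P\|_2^2\ll\int_G|g\ell|^{-1}\|g\|^{-9/2}\,dg.$$
The average of $|a\kappa\ell|^{-1}$ over $\kappa$ is bounded, by \eqref{prob} and $|a\kappa\ell|\gg e^{-t_1}$. So the integral is finite.
\end{proof}

Let $P$ be a holomorphic square-integrable form of weight $k\ge4$ on $\Gamma_\Lambda\backslash\cD$. By completeness there is a compactly supported cutoff function $\beta$, equal to $1$ on any given compact set, with $\|P\overline\partial\beta\|_2$ as small as we like. Suppose that a neighbourhood of its support embeds in $X_N$. We have $\cL^k=\omega\otimes\cL^{k-3}$ on $X_N$, and the curvature of $\cL$ is the invariant K\"ahler form. The $L^2$ estimate for $\overline\partial$ \cite{Dem}, applied on a neat cover, gives a holomorphic form $F$ on $X_N$ with
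\begin{equation}\label{hormander}
\|F-\beta P\|_2\ll\|P\overline\partial\beta\|_2 .
\end{equation}
The constant is independent of $N$, and $F$ depends linearly on $P$. Being square-integrable, $F$ is a cusp form. The same estimate holds for sums of such sections with disjoint supports.

For a Humbert surface we write $z=(\ell,\cZ)$, with $\ell$ rescaled to $Q(\ell)=-1$. If $F$ has weight $k$ and is divisible by $z^\nu$, its \emph{leading term of order $\nu$} is the form $(F/z^\nu)|_{\cD_\Lambda}$ of weight $k+\nu$.

\begin{prop}\label{extension}
Fix $D_0$, $\nu_0$ and $k\ge4$, and let $N$ be sufficiently large. Let $\Lambda$ belong to a Humbert surface of discriminant at most $D_0$, and let $\nu<\nu_0$. Then every $g\in S_{k+\nu}(\Lambda)$ is the leading term of order $\nu$ of some $F\in S_k(N)$ that vanishes to order $\nu_0$ on all other Humbert surfaces of discriminant at most $D_0$. We can take $\|F\|_2\ll\|g\|_2$, uniformly in $N$.
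\end{prop}
\begin{proof}
Only finitely many isometry classes of $\Lambda$ occur. For each, let $J_\Lambda$ be the space of $\Gamma_\Lambda$-invariant holomorphic forms of weight $k$ on $\cD$ with bounded Petersson norm, modulo those divisible by $z^{\nu_0}$. By Cauchy's estimate, leading terms of such forms have bounded norm, so they are cusp forms. Conversely, for $[\cW]\in\cD_\Lambda$ the leading terms of the series in Lemma~\ref{poincare} are the reproducing kernels of $S_{k+\nu}(\Lambda)$, which span. Thus $J_\Lambda$ is finite-dimensional, with graded pieces $S_{k+\nu}(\Lambda)$. Fix a norm on it and a linear choice of square-integrable representatives.

Fix a compact subset of each $\Gamma_\Lambda\backslash\cD$. We claim that for large $N$ the copies of these sets, one for each Humbert surface, embed disjointly in $X_N$. If two points have the same image, we obtain two Humbert lattices in $L$ that are generated by vectors of bounded length for one majorant. If they were distinct, $\det L$ would be bounded. So they are equal. An element of $\Gamma_L$ preserving $\Lambda$ sends $\ell$ to $\pm\ell$, and the sign is positive by \eqref{twoell}. It therefore lies in $\Gamma_\Lambda$, which proves the claim.

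Give $\bigoplus J_\Lambda$, summed over the Humbert surfaces, the $\ell^2$ norm. Cut off the representatives, apply \eqref{hormander}, and take the classes of the resulting cusp form. This defines an endomorphism of $\bigoplus J_\Lambda$. The norm of a class is bounded by a constant times the $L^2$ norm of any representative on a fixed compact set. So for large cutoffs the endomorphism is within $1/2$ of the identity, however many surfaces there are. It is then invertible with bounded inverse.
\end{proof}

\textbf{Base loci in weights four and six.} Let $\Bs_k$ be the set of common zeros of $R_k$ in the Baily--Borel compactification. Let $\cH_{\le D_0}$ be the closure of the union of the Humbert surfaces of discriminant at most $D_0$.

\begin{prop}\label{base}
There is a $D_0$ such that, for all large $N$, the set $\Bs_4\cap\Bs_6$ is finite and lies in $\cH_{\le D_0}$, and every positive-dimensional component of $\Bs_4$ or $\Bs_6$ is a curve in $\cH_{\le D_0}$.
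\end{prop}
\begin{proof}
Call a common zero of $e_4,e_6$ \emph{bad} if it lies in $\Bs_6$ or is a non-isolated point of $\Bs_4$. All points of $\Bs_4\cap\Bs_6$ are bad. By ampleness, every positive-dimensional component of $\Bs_4$ or $\Bs_6$ contains a bad point. Let $x_N$ be bad points, for a sequence of levels tending to infinity. We claim that along a subsequence there is a fixed $D$ such that $\Bs_4\cup\Bs_6\subset\cH_{\le D}$ near $x_N$.

Move $x_N$ to a fixed point $x\in\cD$, so that the lattice $L=L_N$ varies in a fixed space. Choose reduced bases for the majorant at $x$. By \eqref{thick}, along a subsequence some basis vectors converge to independent vectors and the others tend to infinity. The limits span an even lattice $\Lambda$. Its rank is at most four because $|\det L_N|\to\infty$. The Gram matrix of the convergent vectors is eventually constant. By Witt's theorem, after moving by elements of $G$ that tend to $1$, we may assume that $\Lambda\subset L_N$ is primitive and $x_N\to x$.

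Elements of $L_N\otimes L_N$ of bounded norm eventually lie in $\Lambda\otimes\Lambda$. So every compact subset of $\Gamma_\Lambda\backslash\cD$ eventually embeds in $X_N$. By \eqref{hormander}, each series of Lemma~\ref{poincare} for $\Gamma_\Lambda$ is a locally uniform limit of paramodular cusp forms. A positive-dimensional analytic set through $x_N$ meets every small sphere around $x$ once $N$ is large. Therefore $x$ is either a common zero of all limits of forms of weight six, or a non-isolated common zero of all limits of forms of weight four.

If $x=[\cZ]\notin\cD_\Lambda$, choose $\ell\in\Lambda^\perp$ with $(\ell,\cZ)\ne0$. The absolutely convergent power sums of the nonzero numbers $(\overline{\cW},\gamma\cZ)^{-1}$ cannot all vanish. So in both weights some series of Lemma~\ref{poincare} is nonzero at $x$, a contradiction. Hence $x\in\cD_\Lambda$, and $\Lambda$ has signature $(2,r)$ with $r\le2$. The same argument shows that all common zeros in either weight lie in $\cD_\Lambda$.

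If $r=0$, then $\cD_\Lambda=\{x\}$. By Lemma~\ref{torsion}, the series of weight six with $\nu=0$ and $\cW=\cZ$ is nonzero at $x$. So this case does not occur.

If $r=1$, the series restrict onto $S_4(\Lambda)$ and $S_6(\Lambda)$. Suppose that $\Gamma_\Lambda\backslash\cD_\Lambda$ has genus $g$ and has $\nu_2,\nu_3$ elliptic points of orders $2,3$. Then $S_6(\Lambda)$ is the space of sections of a line bundle of degree
$$2g-2+5\deg\cL+\nu_2/2+2\nu_3/3>2g-1,$$
and it has no base points. So all limits of forms of weight four vanish identically on $\cD_\Lambda$. If the curve is compact, $S_4(\Lambda)$ corresponds to degree $8g-8+2\nu_2+2\nu_3\ge g$ and is nonzero. If it is not compact, we use the forms $e_4$. They are locally bounded, since they are pulled back from a fixed variety and the $x_N$ lie over a compact set. Their restrictions lie in the finite-dimensional space $M_4(\Lambda)$ and have constant term $1$, so a limit of them is nonzero on $\cD_\Lambda$. Thus $r=1$ does not occur either.

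So $r=2$, and $\Lambda$ belongs to a Humbert surface of fixed discriminant. For $k=4,6$ choose $\nu$ and $g\in S_{k+\nu}(\Lambda)$ with $g(x)\ne0$. Proposition~\ref{extension} gives forms $F_N$ of bounded $L^2$ norm with leading term $g$. Then $F_N/z^\nu$ has no zero on a fixed neighbourhood of $x$. This proves the claim.

It follows that one $D_0$ works at all bad points of all large levels. Otherwise we could choose, for each $i$, a bad point of level at least $i$ at which $D=i$ fails. This proves the inclusions. No component is a surface, since $e_4,e_6$ do not vanish identically on a Humbert surface. Finally $\Bs_4\cap\Bs_6$ is finite by Propositions~\ref{surface}(i) and~\ref{extension}.
\end{proof}

\textbf{Reduction to Humbert surfaces.} Fix $D_0\ge9$ as in Proposition~\ref{base}.

\begin{prop}\label{reduction}
There is a $\nu_0$ with the following property. Let $N$ be sufficiently large, and let $k\ge18$, or let $k=17$ and $N$ be odd. Then every form in $S_k(N)$ that vanishes to order $\nu_0$ along $\cH_{\le D_0}$ lies in $R_+^2$.
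\end{prop}
\begin{proof}
Choose general $f_4\in R_4$ and $f_6\in R_6$, and let $C$ be their zero scheme. Then choose a general $f_4'\in R_4$, and let $Z\subset C$ be its zero scheme. By Proposition~\ref{base} and Bertini's theorem, $Z$ is finite and $Z=Z'\sqcup Z''$. Here $Z'$ is reduced and avoids $\Bs_4\cup\Bs_6$, while $Z''$ is supported on $C\cap\Bs_4\subset\cH_{\le D_0}$. The set $Z''$ is nonempty, because $R_4$ and $R_6$ vanish at the point $(e^{2\pi i/3},i)$ of the diagonal.

We first bound the lengths in $Z''$. Let $x\in Z''$ lie on $\cD_\Lambda$. By Propositions~\ref{surface}(i) and~\ref{extension}, $C$ meets this Humbert surface in a finite scheme. Its degree $24\theta^2$ depends only on $\Lambda$, so the length of $\cO_{C,x}/(z)$ is bounded. Choose $\nu$, depending only on $\Lambda$, such that $S_{4+\nu}(\Lambda)$ has no interior base points. By Proposition~\ref{extension}, some form in $R_4$ is $z^\nu$ times a unit at $x$. By semicontinuity, the length of $\cO_{Z,x}=\cO_{C,x}/(f_4')$ is at most that of $\cO_{C,x}/(z^\nu)$. It is therefore at most some $\nu_0$ independent of $N$, and $z^{\nu_0}=0$ in $\cO_{Z,x}$.

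Let $\xi$ be a functional on $S_k(N)$ that kills $S_k(N)\cap R_+^2$. It suffices to show that $\xi$ factors through restriction to $Z''$. By Lemma~\ref{curve}(i), it factors through restriction to $Z$. Since $\omega_Z=\cL^{17}$, it is given by pairing with some $s\in H^0(Z,\cL^{17-k})$. For $g\in R_u$ with $1\le u\le4$, the section $sg$ annihilates $H^0(C,\cL^{k-u})$. By Serre duality it extends to $C$. Lemma~\ref{curve}(ii) then gives
\begin{equation}\label{lower}
sR_u\subset R_{u+17-k}|_Z\qquad(1\le u\le4).
\end{equation}

Suppose $k\ge18$. Iterating \eqref{lower}, we find $i$ such that $s^iR_4$ consists of restrictions of forms of weight at most zero. These are constants, and they are zero because $R_4$ vanishes at the points of $Z''$. So $s$ is nilpotent on $Z'$. Since $Z'$ is reduced, $s|_{Z'}=0$, as required.

Suppose $k=17$ and $N$ is odd. Now $s$ is a function, and adding a constant to it does not change $\xi$, by the residue theorem. We must show that $s$ is constant on $Z'$. Let $\varphi$ be the rational map defined by $R_4$. We study it along the Humbert surface of $\Lambda_{2,1}$.

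For large even $\nu$, the spaces $S_{4+\nu}(\Lambda_{2,1})$ and $S_{6+\nu}(\Lambda_{2,1})$ define generically finite maps of that surface. By Proposition~\ref{extension}, they consist of leading terms of forms in $R_4$ and $R_6$, and there are also forms of exact order $\nu+2$. So $R_4$ and $R_6$ both define generically finite maps of $X_N$. By Bertini's theorem $C$ is irreducible, and the closure $C'$ of $\varphi(C)$ is a curve.

We claim that $C'$ is singular. In the notation of \cite[Section 4]{W}, the restriction of $R_4$ to the surface is spanned by $X_2^2-48X_4$, and that of $R_6$ by $X_2^3-72X_2X_4$ and $\Psi$. The equation for $X_8^2$ given there shows that $C$ meets the surface in two distinct points $y,y'$, which differ in the sign of $X_8$. Modulo $f_4$, every $F\in R_4$ vanishes on the surface, necessarily to even order. Its leading term of order two is a quasi-pullback and hence a cusp form, so it equals $c(F)\Psi$. The functional $c$ is nonzero by Proposition~\ref{extension}. Thus $\varphi|_C$ tends to the same point $[c]$ at $y$ and at $y'$.

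On the other hand, Proposition~\ref{extension} gives $F,F'\in R_4$ of the same order, such that the leading term of $F$ vanishes at $y$ but not $y'$, and that of $F'$ vanishes at $y'$ but not $y$. The rational function $F/F'$ on $C'$ then has both $0$ and $\infty$ as limits at $[c]$. This proves the claim.

Let $C'$ span $\mathbb P^r$. It is not a rational normal curve, so its degree exceeds $r$. The set $\varphi(Z')$ is a general hyperplane section of $C'$. By the general position theorem \cite[Chapter III, \S1]{ACGH}, any $r+1$ of its points satisfy a unique linear relation, with all coefficients nonzero. By \eqref{lower}, multiplication by $s$ preserves $R_4|_{Z'}$. Evaluation at $x\in Z'$ is an eigenvector of its transpose, with eigenvalue $s(x)$. The linear relations force all these eigenvalues to agree, so $s$ is constant on $Z'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
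By Theorem~\ref{all}(i) and Lemma~\ref{boundary}, the upper bound follows if $S_k(N)\subset R_+^2$ for $w_0(N)<k\le35$. Take $N$ so large that Proposition~\ref{reduction} holds and Proposition~\ref{extension} holds for $D_0,\nu_0$ in all weights from $4$ to $35$.

Let $F\in S_k(N)$ have order $\nu<\nu_0$ along one of the Humbert surfaces in $\cH_{\le D_0}$. Its leading term is a cusp form of weight $k+\nu>w_\Lambda$. It is therefore a sum of products $ag$ as in Proposition~\ref{surface}(ii). We lift each product as follows.

If $a$ is the restriction of a paramodular form of weight $u\le12$, realize $g$ as a leading term of order $\nu$ in weight $k-u\ge5$. If $a$ and $g$ are cusp forms of weights $u,u'\ge4$, write $\nu=i+i'$ with $0\le i\le u-4$ and $0\le i'\le u'-4$. Then realize them as leading terms of orders $i,i'$ in weights $u-i,u'-i'$. In both cases choose the lift of $g$ to vanish to order $\nu_0$ on the other surfaces.

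Subtracting the lifted products raises the order of $F$ along the given surface. It does not change $F$ below order $\nu_0$ along the others. After finitely many steps $F$ vanishes to order $\nu_0$ along all of $\cH_{\le D_0}$, and Proposition~\ref{reduction} applies. So $w(N)\le w_0(N)$.

Now suppose that neither $4$ nor $9$ divides $N$. If $N$ is even, Lemma~\ref{exceptional} gives a cusp form of weight $18$ for $\Lambda_{2,0}$ outside $(\Psi,e_4,e_6)S$. If $3\mid N$, it gives one of weight $17$ for $\Lambda_{3,0}$. These forms extend to $X_N$ by Proposition~\ref{extension}. Their weights are less than $u+12$, so the extensions are not in $R_+^2$ by Lemma~\ref{indec}. The remaining cases follow from Theorem~\ref{all}(ii).
\end{proof}

At the end of \cite[Section 4]{W}, Williams asks for which levels the restriction to the Humbert surface of discriminant four has as its image the whole ring $A_*$ of forms with boundary values of level one.

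\begin{cor}
The image is $A_*$ for every sufficiently large odd $N$.
\end{cor}
\begin{proof}
By \cite[Section 4]{W}, the ring $A_*$ is generated by $e_4$, $e_6$, cusp forms of weight at most $16$, and one antisymmetric form of weight $12$. The cusp forms extend by Proposition~\ref{extension}. The last generator is a multiple of the antisymmetric part of the restriction of $\cK$, and the image is stable under the symmetry.
\end{proof}

\end{document}
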